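\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ap}{ap}
\DeclareMathOperator{\cor}{cor}

\title{Simplices of full dimension in thin subsets of Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d\geq3$ and $3\leq k\leq d+1$. We show that a compact subset of $\R^d$ of Hausdorff dimension greater than $d-c/(k\log(k/\delta))$ contains a similar copy of every simplex with $k$ vertices and thickness at least $\delta$. Here $c>0$ is an absolute constant. The case $k=d+1$ completes the classification of the finite configurations that are forced by large Hausdorff dimension. The threshold must depend on $\delta$, and we bound it on both sides by the extremal functions in Szemer\'edi's theorem. We also extend Bourgain's theorem on sets of positive density to simplices with $d+1$ vertices in $\R^d$, $d\geq 3$.
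\end{abstract}

\maketitle

\section{Introduction.}

Which finite configurations must appear, up to translation, rotation and dilation, in every large subset of $\R^d$? For sets of positive upper density, Bourgain \cite{Bo} showed that all large dilates of a non-degenerate simplex appear, provided that it has at most $d$ vertices.

When size is measured by Hausdorff dimension there are serious obstructions. Keleti \cite{Ke} on the line, and Falconer \cite{Fa} and Maga \cite{Mag} in the plane, constructed sets of full dimension with no similar copy of a prescribed triple of points. M\'ath\'e \cite{Mat} and Yavicoli \cite{Ya} showed that any linear equation can be avoided by a set of full dimension.

On the positive side, Iosevich and Liu \cite{IL} found equilateral triangles in subsets of $\R^d$, $d\geq4$, of large dimension. The closest result to ours is due to Iosevich and Magyar \cite{IM}. They proved that a simplex with $d$ vertices has a similar copy in every compact subset of $\R^d$ whose dimension exceeds a threshold smaller than $d$. Their threshold is not explicit and depends on the shape of the simplex. They left open whether the planar counterexamples have analogues in higher dimensions, and considered it plausible that they do. For the related problem of finding many congruence classes of simplices, rather than a prescribed shape, see \cite{GIT,PR,PSX}.

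In this paper we show that the plane is an exception. If $d\geq3$, large dimension forces every non-degenerate simplex in $\R^d$, including those with $d+1$ vertices. We also give an explicit threshold and describe how it must deteriorate as the simplex flattens.

The arguments of \cite{Bo,IM} fix all vertices but one and use the curvature of the circle on which the last vertex moves. With $d+1$ vertices the last vertex cannot move. We instead split the simplex into an edge and the opposite face. These span skew affine subspaces, so their stabilizers together generate the whole group of rigid motions. In view of the work of Christ, Nagel, Stein and Wainger \cite{CNSW}, one expects such a generation property to produce smoothing, and we prove this by a direct computation. Splitting a configuration into two groups in order to obtain a linear operator is an idea used by Greenleaf, Iosevich and Taylor \cite{GIT}.

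\section{Main results.}

By a \emph{simplex} we mean an affinely independent set $V=\{v_0,\dots,v_{k-1}\}\subseteq\R^d$. Following \cite{IM}, let $r(V)$ be the smallest distance from a vertex to the affine span of the other vertices, and put $\delta(V):=r(V)/\diam V$. We call $\delta(V)$ the \emph{thickness} of $V$. A \emph{similar copy} of a finite set $V$ is a set $x+\lambda U V$ with $x\in\R^d$, $\lambda>0$ and $U\in SO(d)$. The copy is \emph{congruent} if $\lambda=1$. We write $\dim$ for Hausdorff dimension.

\begin{thm}\label{T1}
There is an absolute constant $c_0>0$ with the following property. Let $d\geq3$, $3\leq k\leq d+1$, $0<\delta\leq1$, and let $E\subseteq\R^d$ be a compact set with
\[
\dim E>d-\frac{c_0}{k\log(k/\delta)}.
\]
Then there is $\lambda_0>0$ such that $E$ contains a congruent copy of every simplex $V$ with $k$ vertices, $\diam V\leq\lambda_0$ and $r(V)\geq\delta\lambda_0$. In particular, $E$ contains a similar copy of every simplex with $k$ vertices and $\delta(V)\geq\delta$.
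\end{thm}

\begin{remark}
The main theorem of \cite{IM} is the last assertion for $k=d$, with an unspecified threshold. Theorem \ref{T1} also shows that the congruence classes of simplices with $d+1$ vertices in $E$ form a set with non-empty interior. For at most $d$ vertices this was proved in \cite{PR}, with better exponents.
\end{remark}

Together with the known counterexamples, Theorem \ref{T1} settles the existence of a threshold for every finite configuration in every dimension.

\begin{thm}\label{T2}
Let $d\geq1$ and let $V\subseteq\R^d$ be a finite set with at least three points. The following are equivalent.
\begin{enumerate}
\item[(i)] There is $s<d$ such that every compact $E\subseteq\R^d$ with $\dim E>s$ contains a similar copy of $V$.
\item[(ii)] Every compact $E\subseteq\R^d$ with $\dim E=d$ contains a similar copy of $V$.
\item[(iii)] $d\geq3$ and $V$ is affinely independent.
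\end{enumerate}
\end{thm}

One might hope for a threshold that does not depend on the shape. There is none. Let $s(d,k,\delta)$ be the supremum of $\dim E$ over the compact sets $E\subseteq\R^d$ which contain no similar copy of some simplex with $k$ vertices and thickness at least $\delta$. Write $[N]=\{0,\dots,N-1\}$. Let $\ap_k(N)$ be the largest density of a subset of $[N]$ with no non-constant $k$-term arithmetic progression. Let $\cor_m(N)$ be the largest density of a subset of $[N]^m$ with no \emph{corner} $\{a,a+q\be_1,\dots,a+q\be_m\}$, $q>0$, where the $\be_j$ are the standard basis vectors. Both densities tend to $0$ as $N\to\infty$, by the multidimensional Szemer\'edi theorem \cite{FK}.

\begin{thm}\label{T3}
Let $d\geq3$ and $3\leq k\leq d+1$. There are $c_d,C_d>0$ such that, for all sufficiently small $\delta>0$ and $N=\lceil1/\delta\rceil$,
\[
c_d\,\frac{\log(1/\cor_{k-1}(N))}{\log N}\ \leq\ d-s(d,k,\delta)\ \leq\ C_d\,\frac{\log(1/\ap_k(N))}{\log N}.
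\]
\end{thm}

\begin{remark}
Behrend and Rankin \cite{Be,Ra} proved that $\ap_k(N)\geq\exp(-C_k(\log N)^{1/\lceil\log_2k\rceil})$. Hence $s(d,k,\delta)\to d$ as $\delta\to0$, and the dependence on $\delta$ in Theorem \ref{T1} is sharp up to a factor $C_d(\log(1/\delta))^{1/\lceil\log_2k\rceil}$. For triangles one also has $\cor_2(N)\leq C\exp(-c(\log N)^{1/600})$, by \cite[Theorem 1.1]{JLLOS} and the comment following it. Thus
\[
c_d\,(\log(1/\delta))^{-599/600}\leq d-s(d,3,\delta)\leq C_d\,(\log(1/\delta))^{-1/2}.
\]
We do not determine $s(d,k,\delta)$ exactly. By Theorem \ref{T3}, any lower bound for $d-s(d,k,\delta)$ yields a bound in Szemer\'edi's theorem.
\end{remark}

The estimate behind Theorem \ref{T1} holds at each fixed scale. It therefore also removes the extra dimension from Bourgain's theorem.

\begin{thm}\label{T4}
Let $d\geq3$ and let $V\subseteq\R^d$ be a simplex with $d+1$ vertices. If a measurable set $A\subseteq\R^d$ has positive upper Banach density, then $A$ contains a congruent copy of $\lambda V$ for every sufficiently large $\lambda$.
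\end{thm}

Our method does not decide whether Theorem \ref{T4} holds for $d=2$.

\section{Proof of Theorem \ref{T1}.}\label{S3}

In Sections \ref{S3}, \ref{S4} and \ref{S7} all implicit constants are absolute. In particular they do not depend on $d$. Spheres and rotation groups carry their invariant probability measures. The Fourier transform is unitary, with kernel $e^{-ix\cdot\xi}$. Dyadic cubes are half-open, $\ell(Q)$ is the side length of $Q$, and $Q_0=[0,1)^d$.

We first magnify a Frostman measure at a place where it is almost extremal. This is a version of \cite[Lemma 1]{IM} with constant close to one. Its use to approximate Lebesgue measure follows Kuca, Orponen and Sahlsten \cite{KOS}.

\begin{lemma}\label{L1}
Let $E\subseteq\R^d$ be compact, $0<s<\dim E$ and $\eta>0$. There are a homothetic copy $E'$ of $E$ and a probability measure $\mu$ on $E'\cap Q_0$ such that
\begin{equation}\label{frost}
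\mu(Q)\leq(1+\eta)\,\ell(Q)^s\quad\text{for all dyadic cubes }Q\subseteq Q_0.
\end{equation}
\end{lemma}

\begin{proof}
By Frostman's lemma \cite{Ma}, $E$ carries a measure $\mu^*$ for which $K:=\sup_Q\mu^*(Q)\ell(Q)^{-s}$ is finite and positive, the supremum being over all dyadic cubes. Choose $Q$ with $\mu^*(Q)\geq K\ell(Q)^s/(1+\eta)$. Restrict $\mu^*$ to $Q$, normalize it, and map $Q$ onto $Q_0$ by a homothety.
\end{proof}

Let $\mu_n$ be the function equal to $\mu(Q)/|Q|$ on each dyadic cube $Q$ of side $2^{-n}$. It is supported in $Q_0$, has integral one, and satisfies
\[
0\leq\mu_n\leq M_n:=(1+\eta)2^{n\beta},\qquad\text{where }\beta:=d-s.
\]
For a simplex $V=\{v_0,\dots,v_{k-1}\}$ define
\[
T_V(f_0,\dots,f_{k-1}):=\int_{SO(d)}\int_{\R^d}\prod_{j=0}^{k-1}f_j(x+Uv_j)\,dx\,dU,
\]
and write $T_V(f):=T_V(f,\dots,f)$. Translating $V$ does not change this form. By the Cauchy--Schwarz inequality,
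\begin{equation}\label{triv}
|T_V(f_0,\dots,f_{k-1})|\leq\|f_0\|_2\|f_2\|_2\prod_{j\neq0,2}\|f_j\|_\infty.
\end{equation}
The main estimate of the paper improves on this at high frequencies.

\begin{lemma}\label{L2}
Let $d\geq3$, $3\leq k\leq d+1$, $\diam V\leq1$ and $r(V)\geq\delta$. If $\wh f_0(\xi)=0$ for $|\xi|<\Lambda$, where $\Lambda\geq1$, then
\[
|T_V(f_0,\dots,f_{k-1})|\ls d\,\delta^{-2}\Lambda^{-1/33}\,\|f_0\|_2\|f_2\|_2\prod_{j\neq0,2}\|f_j\|_\infty.
\]
\end{lemma}

The labelling of the vertices is arbitrary, so any of the functions can play the role of $f_0$. We prove Lemma \ref{L2} in Section \ref{S4}. It has the following consequence.

\begin{lemma}\label{L3}
There is an absolute constant $C_1\geq1$ with the following property. Let $V$ be as in Lemma \ref{L2}, and let $E'$ and $\mu$ be as in Lemma \ref{L1}, with $\eta\leq1/k$ and $\beta\leq1/(68k)$. If
\begin{equation}\label{crit}
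T_V(\mu_n)>C_1(d/\delta)^2\,2^{-n/68}
\end{equation}
for some $n\geq0$, then $E'$ contains a congruent copy of $V$.
\end{lemma}

\begin{proof}
Fix $m\geq0$. Put $g=\mu_{m+1}-\mu_m$ and $\Lambda=2^{33m/34}$. Write $g=g'+g''$, where $\wh{g'}=\wh g\,\1_{|\xi|<\Lambda}$. The function $g$ has mean zero on each dyadic cube of side $2^{-m}$. The Poincar\'e inequality on these cubes, whose constant is $2^{-m}/\pi$ in every dimension, gives
\[
\|g'\|_2^2=\langle g,g'\rangle\leq2^{-m}\|g\|_2\|\nabla g'\|_2\leq2^{-m}\Lambda\|g\|_2\|g'\|_2.
\]
Thus $\|g'\|_2\leq2^{-m/34}\|g\|_2$.

By telescoping, $T_V(\mu_{m+1})-T_V(\mu_m)$ is a sum of $k$ terms. In each of them one argument is $g$ and the others are $\mu_m$ or $\mu_{m+1}$. All these functions have $L^2$ and $L^\infty$ norms at most $M_{m+1}$, and $M_{m+1}^k\ls2^{m/68}$. Applying \eqref{triv} to $g'$ and Lemma \ref{L2} to $g''$, we get
\[
|T_V(\mu_{m+1})-T_V(\mu_m)|\ls kd\,\delta^{-2}\,2^{-m/34}M_{m+1}^k\ls(d/\delta)^2\,2^{-m/68}.
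\]
Summing, we see that for a suitable $C_1$ the hypothesis \eqref{crit} implies $T_V(\mu_m)>0$ for all $m\geq n$. For each such $m$ there are $x_m$ and $U_m$ such that all points of $x_m+U_mV$ lie within $\sqrt d\,2^{-m}$ of $E'$. Since $E'$ and $SO(d)$ are compact, a subsequence converges to a congruent copy of $V$ in $E'$.
\end{proof}

We now prove Theorem \ref{T1}. Put $\beta=c_0/(k\log(k/\delta))$. If $d>k$, the Marstrand--Mattila slicing theorem \cite[Theorem 10.10]{Ma} provides a $k$-dimensional affine subspace which meets $E$ in a set of dimension greater than $k-\beta$. Every simplex with $k$ vertices has a congruent copy in this subspace. So we may assume that $3\leq d\leq k$.

Apply Lemma \ref{L1} with $s=d-\beta$ and $\eta=1/(16k)$. Let $\lambda=1/(4k\sqrt d)$. It suffices to find in $E'$ a congruent copy of each $V$ with $v_0=0$, $\diam V\leq\lambda$ and $r(V)\geq\delta\lambda$. Let $n$ be the least positive integer with
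\[
C_1\big(d/(\delta\lambda)\big)^2\,2^{-n/68}\leq1/4.
\]
Then $n\ls\log(k/\delta)$. If $c_0$ is small enough, it follows that $\beta\leq1/(68k)$ and $M_n\leq1+1/(4k)$.

The function $f=\mu_n/M_n$ satisfies $0\leq f\leq\1_{Q_0}$ and $\int f\geq1-1/(4k)$. Hence for $|z|\leq\lambda$,
\[
\int_{Q_0}\big(1-f(x+z)\big)\,dx\leq\frac1{4k}+|(Q_0+z)\setminus Q_0|\leq\frac1{4k}+\sqrt d\,\lambda=\frac1{2k}.
\]
Since $\prod_j t_j\geq1-\sum_j(1-t_j)$ for $t_j\in[0,1]$, we obtain $T_V(\mu_n)\geq T_V(f)\geq1/2$. Lemma \ref{L3}, with $\delta\lambda$ in place of $\delta$, completes the proof. \qed

\section{An edge and its opposite face.}\label{S4}

This section proves Lemma \ref{L2}. The proof rests on an oscillatory integral estimate, which we establish in Section \ref{S7}.

\begin{lemma}\label{L4}
Let $e_1,e_2,e_3$ be orthonormal vectors in $\R^d$. Let $0<\sigma\leq1$, $\kappa=\sqrt{1-\sigma^2}$ and $\nu=\sigma e_1+\kappa e_3$. Let $R_\theta$ be the rotation by $\theta$ in the plane spanned by $e_1,e_2$ which fixes its orthogonal complement. Suppose that $a\in L^2(S^{d-1})$, and that $b\in L^2(SO(d))$ satisfies $b(UR_\theta)=b(U)$ for all $\theta$. Then for $\xi\neq0$,
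\[
\Big|\int_{SO(d)}a(U\nu)\,b(U)\,e^{i\xi\cdot Ue_2}\,dU\Big|\ls\sigma^{-1}\Big(\frac{\sqrt d}{|\xi|}\Big)^{1/28}\|a\|_2\|b\|_2.
\]
\end{lemma}

We use two standard facts about a uniformly distributed point $\omega\in S^{n-1}$. For $t>0$,
\begin{equation}\label{sphere}
\mathbb P(|\omega_1|\leq t)\ls\sqrt n\,t\quad(n\geq2),\qquad
|\mathbb E\,e^{it\omega_1}|\ls\min(1,\sqrt n/t)\quad(n\geq3).
\end{equation}
Indeed, for $n\geq3$ the density of $\omega_1$ is unimodal with maximum $O(\sqrt n)$, and the case $n=2$ is elementary.

Let $\psi_\rho$ be the centered Gaussian density with covariance $\rho^2I$. Convolution with $\psi_\rho$ multiplies the Fourier transform by $e^{-\rho^2|\xi|^2/2}$. So by Plancherel's theorem,
\begin{equation}\label{lip}
\|(g*\psi_\rho)(\cdot+z)-g*\psi_\rho\|_2\leq|z|\,\rho^{-1}\|g\|_2.
\end{equation}

\begin{proof}[Proof of Lemma \ref{L2}]
We may assume that all the norms on the right-hand side equal one.

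\smallskip
\emph{Choice of coordinates.} Translate $V$ so that $v_2=0$. Let $W$ be the linear span of $v_2,\dots,v_{k-1}$. Its orthogonal complement in the span of $V$ is a two-dimensional plane $P$. Let $\Pi$ be the orthogonal projection onto $P$, and put $z_j=\Pi v_j$ for $j=0,1$. In the triangle $0,z_0,z_1$, the altitudes from $z_0$ and $z_1$ equal the altitudes of $V$ from $v_0$ and $v_1$, so they are at least $\delta$. Thus $|z_1-z_0|\geq\delta$. If $h$ is the altitude from $0$, then computing the area in two ways gives
\[
h\,|z_1-z_0|\geq\delta\max(|z_0|,|z_1|)\geq\tfrac\delta2\,|z_1-z_0|.
\]
Put $\ell=|v_1-v_0|\leq 1$, $\nu=(v_1-v_0)/\ell$ and $\sigma=|\Pi\nu|$. We have shown that
\begin{equation}\label{geom}
\sigma\geq\ell\sigma\geq\delta,\qquad h\geq\delta/2.
\end{equation}

Let $e_1=\Pi\nu/\sigma$, and let $he_2$ be the foot of the altitude from $0$. Then $e_1,e_2$ is an orthonormal basis of $P$, and $\nu=\sigma e_1+\kappa e_3$ with a unit vector $e_3\perp P$. If $\kappa=0$ we take any such $e_3$; one exists because $d\geq3$. The line through $v_0,v_1$ contains a point of $he_2+W$. After translating $V$ by a vector in $W$, we may therefore assume that
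\[
v_0=he_2+\ell_0\nu,\qquad v_1=he_2+\ell_1\nu,\qquad R_\theta v_j=v_j\quad(j\geq2)
\]
for some real $\ell_0,\ell_1$. Also $|\Pi v_1|=|z_1|\leq1$, so $|R_\theta v_1-v_1|\leq|\theta|$.

Define
\[
F(x,U)=f_0(x+Uv_0)f_1(x+Uv_1),\qquad G(x,U)=\prod_{j\geq2}f_j(x+Uv_j).
\]
For each $U$, both functions have norm at most one in $L^2(dx)$, and $G(x,UR_\theta)=G(x,U)$. Let $0<\rho,\tau\leq1$ be parameters, and let $G_\rho$ be the convolution of $G$ with $\psi_\rho$ in the $x$ variable. Then
\[
T_V(f_0,\dots,f_{k-1})=\iint F\,(G-G_\rho)\,dx\,dU+\iint F\,G_\rho\,dx\,dU=:J_1+J_2.
\]

\smallskip
\emph{The term $J_1$.} We have $F(x,U)=H(x+hUe_2,U\nu)$, where $H(x,u)=f_0(x+\ell_0u)f_1(x+\ell_1u)$. Taking Fourier transforms in $x$,
\[
J_1=\int\big(1-e^{-\rho^2|\xi|^2/2}\big)\int\wh H(\xi,U\nu)\,\wh G(-\xi,U)\,e^{ih\xi\cdot Ue_2}\,dU\,d\xi.
\]
Apply Lemma \ref{L4} to the inner integral, and use $1-e^{-t^2/2}\leq t^{1/28}$. The Cauchy--Schwarz inequality in $\xi$, Plancherel's theorem and \eqref{geom} give
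\begin{equation}\label{J1}
|J_1|\ls\sigma^{-1}(\sqrt d\,\rho/h)^{1/28}\ls d\,\delta^{-2}\rho^{1/28}.
\end{equation}

\smallskip
\emph{The term $J_2$.} Substitute $y=x+Uv_1$, and then replace $U$ by $UR_\theta$. For every $\theta$ this gives
\[
J_2=\iint f_0(y-\ell UR_\theta\nu)\,f_1(y)\,G_\rho(y-UR_\theta v_1,U)\,dy\,dU.
\]
If $0\leq\theta\leq\tau$, then by \eqref{lip} we may replace $UR_\theta v_1$ by $Uv_1$ in the last factor, with an error of at most $\tau/\rho$. Averaging over these $\theta$, we find that
\[
|J_2|\leq\frac\tau\rho+\|B\|_{L^2(dy\,dU)},\qquad B(y,U):=\frac1\tau\int_0^\tau f_0(y-\ell UR_\theta\nu)\,d\theta.
\]
By Plancherel's theorem,
\[
\|B\|_2^2=\int|\wh f_0(\xi)|^2\,\frac1{\tau^2}\int_0^\tau\!\!\int_0^\tau\!\int_{SO(d)}e^{i\ell\xi\cdot U(R_\theta\nu-R_{\theta'}\nu)}\,dU\,d\theta\,d\theta'\,d\xi.
\]
Here $|\xi|\geq\Lambda$, and $\ell|R_\theta\nu-R_{\theta'}\nu|=2\ell\sigma|\sin\frac{\theta-\theta'}2|\geq\delta|\theta-\theta'|/2$. By \eqref{sphere}, the integral over $SO(d)$ is $\ls(\sqrt d/(\delta\Lambda|\theta-\theta'|))^{1/2}$. Hence
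\begin{equation}\label{J2}
|J_2|\ls\frac\tau\rho+\Big(\frac{\sqrt d}{\delta\Lambda\tau}\Big)^{1/4}.
\end{equation}
The lemma follows from \eqref{J1} and \eqref{J2} with $\rho=\Lambda^{-28/33}$ and $\tau=\Lambda^{-29/33}$.
\end{proof}

\section{Proofs of Theorems \ref{T2} and \ref{T3}.}

\begin{proof}[Proof of Theorem \ref{T2}]
Theorem \ref{T1} shows that (iii) implies (i), and (i) clearly implies (ii). For the remaining implication we use the following case of the main theorem of \cite{Ya} (see also \cite[Theorem 6.1]{Mat}). If $k\geq2$ and $\phi:(\R^d)^k\to\R$ is a non-zero linear map, then there is a compact set $E\subseteq\R^d$ of dimension $d$ such that $\phi(x_0,\dots,x_{k-1})\neq0$ for all distinct $x_0,\dots,x_{k-1}\in E$.

Suppose that (iii) fails. If $V$ is affinely dependent, there are real $c_j$, not all zero, with $\sum c_j=0$ and $\sum c_jv_j=0$. Otherwise $V$ is a triangle in $\R^2=\mathbb C$, and the same holds with complex $c_j$. In both cases every similar copy of $V$ satisfies $\sum c_jx_j=0$. Taking $\phi$ to be the first coordinate of $\sum c_jx_j$, we see that (ii) fails.
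\end{proof}

In the rest of this section constants may depend on $d$.

\begin{proof}[Proof of the lower bound in Theorem \ref{T3}]
Put $\alpha=\cor_{k-1}(N)$. A coordinate hyperplane contains no corner, so $\alpha\geq1/N$. Let $V$ have $v_0=0$, diameter one and $r(V)\geq\delta$. Put $\gamma=N^{-k-2}/(2k)$. We first show, by the averaging argument of Varnavides \cite{Va}, that if $A\subseteq Q_0$ and $|A|\geq2\cdot3^d\alpha$, then
\begin{equation}\label{varn}
T_{tV}(\1_A)\geq\gamma\quad\text{for some }t\in[\gamma,1].
\end{equation}

Choose $x\in[-1,2]^d$, $t\in[0,1/(kN)]$ and $U\in SO(d)$ uniformly and independently, and let
\[
B=\Big\{a\in[N]^{k-1}:\ x+tU\sum_{j=1}^{k-1}a_jv_j\in A\Big\}.
\]
Each $a$ lies in $B$ with probability $3^{-d}|A|\geq2\alpha$. So with probability at least $\alpha\geq1/N$ the density of $B$ exceeds $\alpha$, and then $B$ contains a corner. There are at most $N^k$ corners. A given corner of side $q$ lies in $B$ with probability at most
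\[
kN\int_0^{1/(kN)}T_{qtV}(\1_A)\,dt\leq kN\int_0^1T_{tV}(\1_A)\,dt.
\]
Therefore $\int_0^1T_{tV}(\1_A)\,dt\geq2\gamma$. Since $T_{tV}(\1_A)\leq1$, this proves \eqref{varn}.

Let $n$ be the least positive integer with $C_1(d/(\gamma\delta))^2\,2^{-n/68}<2^{-k}\gamma$. Then $n\ls\log N$. Put $\beta=c_d\log(1/\alpha)/\log N$, with $c_d$ so small that $\beta\leq1/(68k)$ and $2^{n\beta}\leq\alpha^{-1/2}$. Given a compact set $E$ with $\dim E>d-\beta$, apply Lemma \ref{L1} with $s=d-\beta$ and $\eta=1/k$. The set $A=\{\mu_n\geq1/2\}$ satisfies
\[
|A|\geq\frac1{2M_n}\geq\frac{\alpha^{1/2}}4\geq2\cdot3^d\alpha
\]
if $N$ is large, because $\alpha\to0$. For $t$ as in \eqref{varn} we have $T_{tV}(\mu_n)\geq2^{-k}\gamma$ and $r(tV)\geq\gamma\delta$. By Lemma \ref{L3}, $E'$ contains a congruent copy of $tV$. Hence $s(d,k,\delta)\leq d-\beta$.
\end{proof}

For the upper bound we use self-similar sets that avoid approximate progressions, in the spirit of \cite{FSY,FShY}.

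\begin{proof}[Proof of the upper bound in Theorem \ref{T3}]
For $0<\eps\leq1$ let $V$ have the vertices
\[
v_0=0,\qquad v_1=\be_1,\qquad v_j=j\be_1+\eps\be_j\quad(2\leq j\leq k-1).
\]
The barycentric coordinates of $V$ have gradients of size $O(1/\eps)$, so $\delta(V)\geq c\eps$ for some $c=c(d)\in(0,1]$. Take $\eps=\delta/c$ and $L=\lfloor1/(8\sqrt d\,\eps)\rfloor$. Then $L\leq N\ls L$ for small $\delta$. Let $B\subseteq[L]$ be a set of density $\ap_k(L)$ with no non-constant $k$-term progression, and put
\[
K=\Big\{\sum_{n\geq1}b_n(4L)^{-n}:\ b_n\in B\Big\},\qquad E=K^d.
\]
Then $\dim E\geq d\dim K=d\log|B|/\log(4L)$.

Suppose that $x+\lambda UV\subseteq E$. Choose a coordinate in which $U\be_1$ has absolute value at least $d^{-1/2}$. In this coordinate the vertices give points $y_0,\dots,y_{k-1}\in K$ with
\[
t:=y_1-y_0\neq0,\qquad|y_j-y_0-jt|\leq\sqrt d\,\eps|t|.
\]
Let $n$ be the first position at which the digits of the $y_j$ do not all agree. Remove the common digits and multiply by $(4L)^n$. Then $y_j$ becomes $b^{(j)}+\theta_j$ with $b^{(j)}\in B$ and $0\leq\theta_j<1/4$, and $|t|$ becomes at most $L$. Hence
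\[
|b^{(j+1)}-2b^{(j)}+b^{(j-1)}|<\tfrac12+4\sqrt d\,\eps L\leq1\qquad(1\leq j\leq k-2).
\]
The integers $b^{(j)}$ thus form a non-constant progression in $B$, which is a contradiction.

Covering $[N]$ by at most $2N/L$ intervals of length $L$ shows that $\ap_k(N)\leq2\ap_k(L)$. Consequently
\[
d-s(d,k,\delta)\leq d\,\frac{\log(4/\ap_k(L))}{\log(4L)}\ls\frac{\log(1/\ap_k(N))}{\log N}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{T4}.}

Once Lemma \ref{L2} is available, we can follow Bourgain's argument \cite{Bo}. Here $k=d+1$, and constants may depend on $V$. Assume that $v_0=0$ and $\diam V=1$. By hypothesis there is $\alpha>0$ such that $|A\cap Q|\geq\alpha|Q|$ for arbitrarily large cubes $Q$.

Suppose that the conclusion fails. Let $\eps>0$ be small and $J=\lceil\eps^{-2}\rceil$. Choose $\lambda_1,\dots,\lambda_J$ with $\lambda_{j+1}\geq\eps^{-2}\lambda_j$ such that $A$ contains no congruent copy of any $\lambda_jV$. Choose $Q$ as above with side at least $\lambda_J/\eps$, and let $f=\1_{A\cap Q}$. The annuli $\eps/\lambda_j\leq|\xi|<1/(\eps\lambda_j)$ are disjoint, so the integral of $|\wh f|^2$ over one of them is at most $\eps^2|Q|$. Rescale so that the corresponding $\lambda_j$ equals one. Then $T_V(f)=0$.

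Let $g=f*\psi_\rho$ with $\rho=\eps^{-1/2}$, so that $0\leq g\leq1$ and $\|g\|_2\leq|Q|^{1/2}$. For $|\xi|<\eps$ we have $1-e^{-\rho^2|\xi|^2/2}\leq\eps$. Hence the part of $f-g$ with frequencies $|\xi|<1/\eps$ has $L^2$ norm $\ls\eps|Q|^{1/2}$. By telescoping, \eqref{triv} and Lemma \ref{L2},
\[
T_V(g)=|T_V(f)-T_V(g)|\ls\eps^{1/33}|Q|.
\]
On the other hand, \eqref{lip} gives $|T_V(g)-\int g^k|\ls\eps^{1/2}|Q|$. The side of $Q$ is at least $\rho\,\eps^{-1/2}$, so $\int_{3Q}g\geq\alpha|Q|/2$ for small $\eps$. By H\"older's inequality, $\int g^k\gtrsim\alpha^k|Q|$. Altogether $\alpha^k\ls\eps^{1/33}$, which is false for small $\eps$. \qed

\section{Oscillatory integrals on the rotation group.}\label{S7}

It remains to prove Lemma \ref{L4}. We reduce it to an estimate for an operator on an interval. With $\sigma$ and $\kappa$ as in that lemma, let
\begin{align*}
D(s,t)&:=(1-s^2)(1-t^2)-(\kappa-st)^2\\
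&\phantom{:}=\sigma^2(1-s^2)-(t-\kappa s)^2=\sigma^2(1-t^2)-(s-\kappa t)^2,
\end{align*}
and let $\Omega=\{D>0\}\subseteq(-1,1)^2$. On $\Omega$ we have $D\leq\sigma^2$ and $|\partial_tD|\leq4$.

\begin{lemma}\label{L5}
Let $\lambda>0$ and $p\in\R$. Let $\Phi$ be a smooth real function on $\Omega$ with
\[
\Phi_{st}=\lambda\sigma D^{-3/2}(p-st).
\]
Then the operator on $L^2([-1,1])$ with kernel $\1_\Omega D^{-1/2}e^{\pm i\Phi}$ has norm $\ls\sigma^{-1}\lambda^{-1/28}$, uniformly in $p$.
\end{lemma}

\begin{proof}
By conjugation it suffices to treat the plus sign. For fixed $s$, put $A_s=\sigma\sqrt{1-s^2}$ and substitute $t=\kappa s+A_s\cos\theta$, $0<\theta<\pi$. Then $\sqrt D=A_s\sin\theta$ and $D^{-1/2}|dt|=d\theta$. So for every $\eta>0$,
\begin{equation}\label{schur}
\int_{D>0}D^{-1/2}\,dt=\pi,\qquad\int_{0<D<\eta^2}D^{-1/2}\,dt\leq\frac{\pi\eta}{A_s}.
\end{equation}
The same holds with $s$ and $t$ interchanged. By Schur's test the norm is at most $\pi$, so we may assume that $\lambda\geq1$. Put $\eta=\lambda^{-1/14}$. We split $\Omega$ into four regions and bound the corresponding operators.

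\smallskip
\emph{The region $0<D<\eta^2$.} At each point of $\Omega$ we have $\max(A_s,A_t)\geq\sigma^2/2$. Otherwise $1-s^2$ and $1-t^2$ would both be less than $\sigma^2/4$. This would give $|st|>1-\sigma^2/4$ and $|\kappa-st|<\sigma^2/4$, and hence $\kappa>1-\sigma^2/2\geq\sqrt{1-\sigma^2}$, which is absurd. Split the region according to whether $A_s\geq\sigma^2/2$. By \eqref{schur} and Schur's test, each part has norm $\ls\sigma^{-1}\eta^{1/2}$.

\smallskip
\emph{The region $D\geq\eta^2$, $|p-st|<\eta^4$.} Its area is at most
\[
\int_{-1}^1\min(2,2\eta^4/|s|)\,ds\leq2\eta^3\int_{-1}^1|s|^{-3/4}\,ds\ls\eta^3.
\]
The kernel is bounded by $1/\eta$ there, so the Hilbert--Schmidt norm is $\ls\eta^{1/2}$.

\smallskip
\emph{The regions $\Omega_\pm=\{D\geq\eta^2,\ \pm(p-st)\geq\eta^4\}$.} Since $D$ is concave and $st$ is linear in each variable separately, the horizontal and vertical sections of $\Omega_\pm$ are intervals. On $\Omega_\pm$ the function $\Phi_{st}$ has constant sign, and
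\[
|\Phi_{st}|\geq\lambda\eta^4,\qquad|\Phi_{stt}|\leq(6\eta^{-2}+\eta^{-4})\,|\Phi_{st}|.
\]
If $S$ is the corresponding operator, then $SS^*$ has the kernel
\[
K(s,s')=\int_Ie^{i\Psi(t)}w(t)\,dt,
\]
where $I$ is an interval, $\Psi(t)=\Phi(s,t)-\Phi(s',t)$ and $w(t)=(D(s,t)D(s',t))^{-1/2}$. For $t\in I$, the segment from $(s',t)$ to $(s,t)$ lies in $\Omega_\pm$. Integrating $\Phi_{st}$ and $\Phi_{stt}$ along it, we get
\[
|\Psi'|\geq\lambda\eta^4|s-s'|,\qquad|\Psi''|\ls\eta^{-4}|\Psi'|.
\]
Moreover $w\leq\eta^{-2}$ and $|w'|\ls\eta^{-4}$. One integration by parts gives $|K(s,s')|\ls\eta^{-10}(\lambda|s-s'|)^{-1}$. Taking the geometric mean with the trivial bound $2\eta^{-2}$ yields
\[
|K(s,s')|\ls\eta^{-6}\lambda^{-1/2}|s-s'|^{-1/2}.
\]
By Schur's test, $\|S\|\ls\eta^{-3}\lambda^{-1/4}=\eta^{1/2}$.

Since $\eta^{1/2}=\lambda^{-1/28}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L4}]
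\emph{The case $d=3$.} Orient $\R^3$ by $e_1,e_2,e_3$. The rotations $R_\theta$ form the stabilizer of $e_3$, so we may regard $b$ as a function of $Ue_3\in S^2$. Write $\xi=\lambda n$ with $\lambda=|\xi|$. Describe a point of $S^2$ by its height in the direction $n$ and its longitude around $n$. In these coordinates the measure on $S^2$ is a product of uniform measures.

The point $y=U^{-1}n$ is uniformly distributed on $S^2$. Let $y_j=y\cdot e_j$. The heights of $U\nu$ and $Ue_3$ are $s=\sigma y_1+\kappa y_3$ and $t=y_3$, and $D(s,t)=\sigma^2y_2^2$. On each hemisphere $\pm y_2>0$, the pair $(s,t)$ ranges over $\Omega$, the measure is $ds\,dt/(4\pi\sqrt D)$, and
\[
\xi\cdot Ue_2=\lambda y_2=\pm\lambda\sqrt D/\sigma.
\]
Let $\varphi$ and $\varphi+\chi$ be the longitudes of $Ue_3$ and $U\nu$. Haar measure is invariant under rotations about $n$ acting on the left, so $\varphi$ is uniform and independent of $y$. The identities $Ue_3\cdot U\nu=\kappa$ and $Ue_3\times U\nu=\sigma Ue_2$ give
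\[
\sqrt{(1-s^2)(1-t^2)}\;e^{i\chi}=\kappa-st\pm i\sqrt D.
\]
Thus $\chi=\pm\phi(s,t)$, where
\[
\phi(s,t)=\arccos\frac{\kappa-st}{\sqrt{(1-s^2)(1-t^2)}}.
\]
Expand $a=\sum_ma_m(s)e^{im\varphi}$ and $b=\sum_mb_m(t)e^{im\varphi}$ in the longitude. The integral in the lemma equals
\begin{equation}\label{modes}
\frac1{4\pi}\sum_\pm\sum_{m\in\mathbb Z}\iint_\Omega a_m(s)\,b_{-m}(t)\,e^{\pm i\Phi_m(s,t)}\,\frac{ds\,dt}{\sqrt D},\qquad\Phi_m:=\frac\lambda\sigma\sqrt D+m\phi.
\end{equation}
Direct differentiation gives
\[
\partial_s\sqrt D=\frac{\kappa t-s}{\sqrt D},\qquad\partial_s\phi=\frac{t-\kappa s}{(1-s^2)\sqrt D},
\]
and then
\[
\partial_t\partial_s\sqrt D=\frac{\sigma^2(\kappa-st)}{D^{3/2}},\qquad\partial_t\partial_s\phi=\frac{\sigma^2}{D^{3/2}}.
\]
So $\Phi_m$ satisfies the hypothesis of Lemma \ref{L5} with $p=\kappa+m\sigma/\lambda$. By that lemma, the Cauchy--Schwarz inequality in $m$ and Parseval's identity, \eqref{modes} is $\ls\sigma^{-1}\lambda^{-1/28}\|a\|_2\|b\|_2$.

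\smallskip
\emph{The general case.} Let $X$ be the span of $e_1,e_2,e_3$, and let $\Pi_X$ be the orthogonal projection onto $X$. Let $\Gamma\cong SO(3)$ be the group of rotations fixing $X^\perp$ pointwise. Replace $U$ by $UZ$ and average over $Z\in\Gamma$. For fixed $U$ the phase is $\Pi_XU^{-1}\xi\cdot Ze_2$, so the three-dimensional case applies to the integral in $Z$. The quantity $|\Pi_XU^{-1}\xi|$ does not change when $U$ is replaced by $UZ$. By the Cauchy--Schwarz inequality in $U$, the integral in the lemma is therefore
\begin{equation}\label{weight}
\ls\sigma^{-1}\Big(\int_{SO(d)}|\Pi_XU^{-1}\xi|^{-1/14}\,|a(U\nu)|^2\,dU\Big)^{1/2}\|b\|_2.
\end{equation}

Now replace $U$ by $UY$ in \eqref{weight}, and average over the rotations $Y$ that fix $\nu$. This leaves $a(U\nu)$ unchanged. Write $U^{-1}\xi=\zeta_0\nu+\zeta'$ with $\zeta'\perp\nu$. Since $\nu$ and $e_2$ are orthonormal vectors in $X$,
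\[
|\Pi_XY^{-1}U^{-1}\xi|^2\geq\zeta_0^2+(\zeta'\cdot Ye_2)^2.
\]
The vector $Ye_2$ is uniformly distributed on the unit sphere of $\nu^\perp$. So the right-hand side has the same distribution as $\zeta_0^2+|\zeta'|^2\omega_1^2\geq|\xi|^2\omega_1^2$, with $\omega$ uniform on $S^{d-2}$. By \eqref{sphere}, $\mathbb E|\omega_1|^{-1/14}\ls d^{1/28}$. The integral in \eqref{weight} is thus $\ls(\sqrt d/|\xi|)^{1/14}\|a\|_2^2$, and the lemma is proved.
\end{proof}

\end{document}
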